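\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pt}{P_{\mathbb{V}^{\perp}_{\theta}}}
\newcommand{\mm}{\mathfrak{m}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\title[Exceptional sets for vertical projections]{Sharp exceptional set estimates for vertical projections in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The sharp bound is found for the dimension of the set of angles at which a set of prescribed Korányi dimension in the first Heisenberg group has a vertical projection of small Euclidean dimension. A bound is also proved with the Korányi metric on the image. At the critical exponent it is sharp for sets of dimension at least $5/2$.
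\end{abstract}
\maketitle

\section{Introduction}
This paper determines how many of the vertical projections of a set in the Heisenberg group can be small. For orthogonal projections $\pi_\theta$ of a Borel set $K$ in the plane, the directions in which the dimension is smaller than expected form a null set \cite{marstrand}. The dimension of this set was studied in \cite{kaufman,km,falconer82,bourgain,os}, and the sharp estimate
\begin{equation}\label{oberlin}
\dim\{\theta:\dim \pi_\theta K<\sigma\}\le\max\{0,2\sigma-\dim K\},\qquad \sigma\le\min\{\dim K,1\},
\end{equation}
was proved by Ren and Wang \cite{rw}. Work on the corresponding questions in the Heisenberg group started with \cite{bdfmt,bfmt}, and has concentrated on statements for almost every angle.

The conventions are those of \cite{harris}. The group $\HH$ is $\mathbb{C}\times\mathbb{R}$ with the product
\[ (z,t)\ast(\tilde z,\tilde t)=\big(z+\tilde z,\ t+\tilde t+2\im(z\overline{\tilde z})\big), \]
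and it carries the Korányi metric $d_{\HH}(p,\tilde p)=\|p^{-1}\ast\tilde p\|$, where $\|(z,t)\|=(|z|^4+t^2)^{1/4}$. For subsets of $\HH$, the symbol $\dim$ means Hausdorff dimension in this metric, and $\dim_E$ means Euclidean Hausdorff dimension. Given $\theta\in[0,\pi)$, write
\begin{equation}\label{coords}
z=(x+iu)e^{i\theta},\qquad v=t-2xu.
\end{equation}
The vertical projection onto $\mathbb{V}_\theta^\perp=ie^{i\theta}\mathbb{R}\times\mathbb{R}$ is $\Pt(z,t)=(iue^{i\theta},v)$.

It was conjectured in \cite{bdfmt} that a Borel set $A$ with $\dim A=s$ satisfies
\begin{equation}\label{conj}
\dim\Pt A\ge\min\{s,3\}\quad\text{for a.e.~}\theta,
\end{equation}
and this was proved there for $s\le1$. For $s>2$, partial bounds were given by Fässler and Hovila \cite{fh} and by Harris \cite{harris}, who obtained $s/2$ for $s\le 5/2$ and $s(s+2)/(4s-1)$ for $s>5/2$. Fässler and Orponen \cite{fo} proved \eqref{conj} for $s\le2$ and for $s\ge3$, and showed that
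\begin{equation}\label{fobound}
\dim_E\Pt A\ge\min\{s-1,2\}\quad\text{for a.e.~}\theta.
\end{equation}
For $2<s<3$, Harris \cite{harrispacking} proved \eqref{conj} with packing dimension on the left, together with a lower bound slightly above $1+s/2$ for Hausdorff dimension.

The first result here is the full analogue of \eqref{oberlin} for \eqref{fobound}. Throughout,
\[ d=\max\{s/2,\ s-1\}, \]
which is the least Euclidean dimension of a set of Korányi dimension $s$.

\begin{theorem}\label{main}
Let $A\subseteq\HH$ be an analytic set with $\dim A=s\in(0,4)$, and let $0<\sigma\le\min\{d,2\}$. Then
\[ \dim\left\{\theta:\dim_E\Pt A<\sigma\right\}\le\max\left\{0,\ 2\sigma-\frac{3d}{2},\ 2\sigma-d-1\right\}. \]
For each $s$ there is a compact set $A$ of dimension $s$ for which equality holds for all such $\sigma$.
\end{theorem}

For example, if $s\le3$ then $\dim_E\Pt A\ge3d/4$ outside a set of angles of dimension zero, and $3/4$ cannot be increased. The second result has the Korányi metric on both sides.

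\begin{theorem}\label{main2}
Let $A\subseteq\HH$ be an analytic set with $\dim A=s\in(2,4)$, and let $0<\sigma\le\min\{s,3\}$. Then
\[ \dim\left\{\theta:\dim\Pt A<\sigma\right\}\le\max\left\{\frac{4-s}{2},\ 2\sigma-\frac{3s+1}{2},\ 2\sigma-s-2\right\}. \]
The compact set in Theorem~\ref{main} gives equality whenever the second or third term attains the maximum.
\end{theorem}

At the critical exponent this reads
\[ \dim\left\{\theta:\dim\Pt A<\min\{s,3\}\right\}\le\begin{cases}(4-s)/2&\text{if }2<s\le5/2,\\ (s-1)/2&\text{if }5/2\le s\le3,\\ 4-s&\text{if }3\le s<4,\end{cases} \]
and the last two lines are sharp. The right-hand side is less than 1 when $s\ne3$, so \eqref{conj} for $2<s<3$ is contained as a special case. The term $(4-s)/2$ is not claimed to be optimal, and the sharp Korányi bound is left open where that term dominates.

The proof follows the information carried by a random point and a random angle through all scales. Suppose the projection loses information at a set of scales $\mathcal X$, and the angle carries information at a set of scales $\mathcal S$. The planar theorem of Ren and Wang, applied over short ranges of scales, shows that the image has horizontal information at the scales $\mathcal X+\mathcal S$ and vertical information at the scales $\mathcal X+\mathcal X+\mathcal S$. If $\mathcal X$ and $\mathcal S$ have densities $\xi$ and $\tau$, this suggests that the image has dimension at least $(\xi+\tau)+(2\xi+\tau)$. Balancing this against $d-\xi$ gives the exponent $3/4$. The obstacle is that the two kinds of information are measured under different conditioning, so they could be counted twice. Lemmas~\ref{path} and~\ref{steps} rule this out.

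Several ingredients come from earlier work. The relation between vertical projections and planar incidences is from \cite{fop}, and the study of the curves $\theta\mapsto v$ is from \cite{fo}. Submodular branching functions of three scales were used in \cite{cpz}, combinatorics of Lipschitz functions of the scale in \cite{ks}, and information at a single typical point in \cite{ls}. The counting in Lemma~\ref{steps} adapts an argument of Besicovitch \cite{besicovitch} on densities of sumsets. The example is a Heisenberg version of the one in \cite{km}.

\subsection{Notation and preliminaries}
The notation $a\lesssim b$ allows a constant depending on the fixed measures, but not on the scale. Frostman's lemma is used in the form given in \cite{howroyd}. By \cite{brsc},
\begin{equation}\label{compare}
\dim A\le\min\{2\dim_EA,\ \dim_EA+1\}.
\end{equation}

For a fixed point of $\HH$, primes denote derivatives of the functions \eqref{coords} in $\theta$. Thus $u'=-x$, $x'=u$, $v'=2(x^2-u^2)$ and $v''=8xu$, and
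\begin{equation}\label{rotate}
\begin{aligned}
u(\theta+\psi)&=u(\theta)\cos\psi-x(\theta)\sin\psi,\\
v(\theta+\psi)&=v(\theta)+\tfrac12v'(\theta)\sin2\psi+\tfrac14v''(\theta)(1-\cos2\psi).
\end{aligned}
\end{equation}
For a fixed angle, the vertical coordinate of $p^{-1}\ast\tilde p$ is
\begin{equation}\label{vertical}
\tilde v-v+2(x+\tilde x)(\tilde u-u).
\end{equation}

For $\alpha,\beta\in[0,1]$, let $\alpha\oplus\beta=\min\{1,\alpha+\beta\}$ if both are positive, and let $\alpha\oplus\beta=0$ otherwise. This operation is associative. For measurable $f,g:\mathbb R\to[0,1]$, define
\begin{align*}
(f\boxplus g)(b)&=\esssup_{a}f(a)\oplus g(b-a),\\
Y(b,c)&=\esssup_{a>c-b}f(a)\oplus g(b-a),\\
Z(b,c)&=\esssup_{a_1<\min\{a_2,c-b\}}f(a_1)\oplus f(a_2)\oplus g(c-a_1-a_2).
\end{align*}
These are lower semicontinuous, by continuity of translation in $L^1$. Call $f$ \emph{$\tau$-dense} on $[\lambda,n]$ if $\int_\lambda^rf\ge\tau(r-\lambda)$ for all $r\in[\lambda,n]$, and put
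\[ \mm_\tau(f;\lambda,n)=\min_{\lambda\le m\le n}\left\{\int_\lambda^mf+\tau(m-\lambda)+n-m\right\}. \]
If $f$ is $\xi$-dense on $[\lambda,n]$, then $\mm_\tau(f;\lambda,n)\ge\min\{1,\xi+\tau\}(n-\lambda)$. A \emph{path} is a polygonal curve in the $(b,c)$ plane along which both coordinates are nondecreasing. Derivatives are set to zero where they do not exist.

A dyadic $\Delta$-tube is the union of the lines whose slope and intercept lie in a given dyadic $\Delta$-square. A family of dyadic $\Delta$-squares is a $(\Delta,\gamma,C)$-set if, for each $r\in[\Delta,1]$, a proportion at most $Cr^\gamma$ of them meet any given $r$-ball. The same term is applied to tubes through their parameter squares. The following is the only deep result that is needed.

\begin{theorem}[{\cite[Theorem 4.1]{rw}}]\label{renwang}
Given $\alpha\in(0,1]$, $\gamma\in(0,2]$ and $\epsilon>0$, there is $\eta>0$ such that the following holds for small $\Delta$. Let $\mathcal Q$ be a $(\Delta,\gamma,\Delta^{-\eta})$-set of squares in $[0,1]^2$, and let $\mathcal T$ be a family of dyadic $\Delta$-tubes with slopes in $[-1,1]$. Suppose that for each $Q\in\mathcal Q$ there is a $(\Delta,\alpha,\Delta^{-\eta})$-set of $J$ tubes in $\mathcal T$ that all meet $Q$. Then
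\[ \#\mathcal T\gtrsim J\Delta^{\epsilon-\min\{\gamma,(\gamma+\alpha)/2,1\}}. \]
\end{theorem}

\section{Proof of lemmas and the main theorems}
Fix $0<s<4$ and $0<\tau<1$. Let $\mu$ and $\nu$ be compactly supported probability measures on $\HH$ and $[0,\pi)$ with
\[ \mu(B_{\HH}(p,r))\lesssim r^s,\qquad \nu(B(\theta,r))\lesssim r^\tau, \]
and let $\PP=\mu\times\nu$. For $k\ge1$ put $\delta=2^{-k}$, and read $\delta^a$ as $2^{-\lfloor ak\rfloor}$. If $F$ is a real function of $\omega=(p,\theta)$, let $F_a$ be $F$ rounded down to a multiple of $\delta^a$. Put $\vartheta=\theta_{10}$. The functions $x,u,v,v',v''$ are evaluated at the angle $\vartheta$ unless another angle is specified.

A \emph{variable} is a tuple of rounded functions. The variables used below come from a fixed finite list of formulas, with exponents in $[0,10]$ as parameters. Hence there are only $k^{O(1)}$ of them for each $k$. Write $\PP(V\mid W)$ for the conditional probability of the value $V(\omega)$ given the value $W(\omega)$. For fixed $\omega$ and a fixed nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, define
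\[ h(V\mid W)=\lim_{\mathcal U}\ -k^{-1}\log_2\PP(V\mid W). \]
The chain rule $h(V,V^*\mid W)=h(V\mid W)+h(V^*\mid V,W)$ is immediate. For a.e.~$\omega$, every $\mathcal U$ and all variables,
\begin{gather}
0\le h(V\mid W,W^*)\le h(V\mid W),\label{conditioning}\\
h(V\mid W)\le r\quad\text{if $V$ takes $\lesssim\delta^{-r}$ values on each level set of $W$.}\label{counting}
\end{gather}
Indeed, $\PP(V\mid W)/\PP(V\mid W,W^*)$ has expectation at most 1, and $1/\PP(V\mid W)$ has expectation at most the number of values. By Markov's inequality and the Borel--Cantelli lemma, for large $k$ none of these exceeds its bound by more than a fixed power of $k$. When \eqref{counting} applies with $r=0$, the variable $W$ is said to \emph{determine} $V$. Every statement about $h$ below holds for a.e.~$\omega$ and every $\mathcal U$.

The first lemma puts Theorem~\ref{renwang} into this language. It concerns a variable $C$ and bounded functions $U,V,M$ from the fixed list. Put $N=V-MU$, so that the point $(U,V)$ lies on the line with slope $M$ and intercept $N$. Write
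\[ Q_r=(U_r,V_r),\qquad T_r=(M_r,N_r),\qquad I_r=h(Q_r\mid C)-h(Q_r\mid C,T_r). \]

\begin{lemma}\label{local}
Given $\alpha,\beta\in[0,1]$ and $\epsilon>0$, there is $\eta>0$ with the following property. If $0<w\le1$ and
\[ h(M_r\mid C,Q_w)\ge\alpha r-\eta w,\qquad h(U_r\mid C,T_w)\ge\beta r-\eta w\qquad(0\le r\le w), \]
then $I_r\ge(\alpha\oplus\beta)r-\epsilon w$ for $0\le r\le w$.
\end{lemma}
\begin{proof}
It may be assumed that $\alpha,\beta,\epsilon$ are positive rationals. Fix a rational $\gamma\in(0,2]$, put $\gamma^*=\min\{\gamma,(\gamma+\alpha)/2,1\}$, and take $\eta$ from Theorem~\ref{renwang}. The first claim is that
\begin{equation}\label{onestep}
\left.\begin{aligned}h(Q_r\mid C)&\ge\gamma r-\eta w/4\\ h(M_r\mid C,Q_w)&\ge\alpha r-\eta w/4\end{aligned}\right\}\text{ for all }r\le w\quad\Longrightarrow\quad I_w\ge(\gamma^*-2\epsilon)w.
\end{equation}
Put $\Delta=\delta^w$. Consider the event on which
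\[ \PP(Q_r\mid C)\le\Delta^{-\eta/2}\delta^{\gamma r},\qquad \PP(M_r\mid C,Q_w)\le\Delta^{-\eta/2}\delta^{\alpha r}\qquad(r\le w), \]
while the numbers $\pi_1=\PP(Q_w\mid C)$, $\pi_2=\PP(T_w\mid C)$ and $\pi_3=\PP(Q_w,T_w\mid C)$ satisfy $\pi_3\le\Delta^{2\epsilon-\gamma^*}\pi_1\pi_2$. The part where $\pi_3<\Delta^{10}$ has probability $\lesssim\Delta$. Split the rest into $O(k^3)$ pieces according to the dyadic sizes of the $\pi_i$.

Let $\chi=\min\{\eta,\epsilon\}/4$, and suppose that some piece has probability at least $\Delta^\chi$ given some value of $C$. Keep the squares $Q_w$ on which the piece has conditional probability at least $\Delta^\chi/2$. There are $\gtrsim\Delta^\chi/\pi_1$ of these, and $\lesssim\Delta^{-\eta/2}\delta^{\gamma r}/\pi_1$ of them lie in any $\delta^r$-square. Each meets $\gtrsim\Delta^\chi\pi_1/\pi_3$ tubes $T_w$ that occur with it in the piece, and $\lesssim\Delta^{-\eta/2}\delta^{\alpha r}\pi_1/\pi_3$ of those have slope in any $\delta^r$-interval. In total there are $\lesssim1/\pi_2$ tubes. After a rescaling by a constant, Theorem~\ref{renwang} gives
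\[ 1/\pi_2\gtrsim\Delta^{\chi+\epsilon-\gamma^*}\pi_1/\pi_3, \]
which is impossible for small $\Delta$.

The event therefore has probability $\lesssim k^3\Delta^\chi$. This is summable over $k$ and over the $k^{O(1)}$ choices of parameters with $w$ bounded below. The probabilities in the definition of the event are monotone in $r$, so finitely many values of $r$ suffice when passing to the limit. Thus \eqref{onestep} follows from the Borel--Cantelli lemma.

Now suppose that the lemma holds, for every $\epsilon$, with some rational $\iota\in[0,1]$ in place of $\alpha\oplus\beta$. This is trivial for $\iota=0$. Since
\[ h(Q_r\mid C)\ge I_r+h(U_r\mid C,T_w), \]
the implication \eqref{onestep} applies with $\gamma=\iota+\beta$ at each scale between $\epsilon w$ and $w$, provided the errors are small enough. At smaller scales $I_r\ge0$ suffices. So the lemma holds with $\min\{\iota+\beta,(\iota+\alpha+\beta)/2,1\}$ in place of $\iota$. The iterates of this map, starting from 0, increase to $\alpha\oplus\beta$.
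\end{proof}

Let $G(e)=h(\theta_e)$, and let $g=G'$ on $(0,4)$ and $g=0$ elsewhere. Then $0\le g\le1$, and $g$ is $\tau$-dense on $[0,4]$. For nonnegative $a,b,c$ with $c\le a+b$, put
\[ B(a,b,c)=\big(x_a,\ u_b,\ (v+4x_au)_c\big),\qquad H(a,b,c)=h(B(a,b,c)\mid\vartheta). \]
Fix $\vartheta$. By \eqref{vertical}, each level set of $B(a,b,c)$ is covered by $O(1)$ left translates of the box $\{|x|\le\delta^a,|u|\le\delta^b,|t|\le\delta^c\}$, and each such translate meets $O(1)$ level sets. It follows that $H$ is nondecreasing and 1-Lipschitz in each argument. By \eqref{conditioning} it is also \emph{submodular}: an increment in one argument does not grow when the other arguments are increased. The Frostman condition gives $H(r,r,2r)\ge sr$, and hence
\begin{equation}\label{frost}
H(r,r,c)\ge\max\{sc/2,\ sr-(2r-c)\}\qquad(r\le c\le2r).
\end{equation}
In particular $H(r,r,r)\ge dr$.

From now on, $o(w)$ refers to a sequence $w\to0$ along which the other parameters may vary, and it is uniform in $r\in[0,w]$. The next lemma passes information from a source coordinate $S_r$ to a target coordinate $R_r$ inside a cell $\mathcal C$, in four situations.
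\[
\begin{array}{c|c|c|c|c|l}
&\mathcal C&S_r&R_r&e&\text{conditions}\\ \hline
\text{(i)}&B(a,b,c)&x_{a+r}&u_{b+r}&b-a&c\le a+b\\
\text{(ii)}&(x_a,u_1,v_c)&x_{a+r}&v_{c+r}&c-a&a+w\le1\le c\\
\text{(iii)}&(v''_a,v'_b,v_c)&v'_{b+r}&v_{c+r}&c-b&b-e+w\le a\le b\\
\text{(iv)}&(v''_a,v'_b,v_c)&v''_{a+r}&v'_{b+r}&b-a&c=b+e
\end{array}
\]
In each case it is assumed that $e\ge w$. In (ii) it is also assumed that $|x|\gtrsim1$ on $\supp\PP$.

\begin{lemma}\label{transfer}
\emph{(a)} In each of the four situations, if
\[ h(S_r\mid\mathcal C,R_w,\vartheta)\ge\alpha r-o(w),\qquad G(e+r)-G(e)\ge\beta r-o(w), \]
then $h(R_r\mid\mathcal C,\vartheta)\ge(\alpha\oplus\beta)r-o(w)$.

\emph{(b)} Let $c=a+b$, and suppose that
\begin{align*}
H(a+r,b+w,c+w)-H(a,b+w,c+w)&\ge\alpha r-o(w),\\
H(a+w,b+r,c+w)-H(a+w,b,c+w)&\ge\beta r-o(w).
\end{align*}
Then the quantity
\begin{multline*}
I(a,b)=H(a+w,b,c+w)+H(a,b+w,c+w)\\-H(a+w,b+w,c+w)-H(a,b,c)
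\end{multline*}
is at least $(\alpha\oplus\beta)w-o(w)$.
\end{lemma}
\begin{proof}
For (a), put $\psi=\vartheta-\theta_e$, so that $|\psi|\le\delta^e$. Let $C$ consist of $\theta_e$ and the variable $\mathcal C$ formed at the angle $\theta_e$ instead of $\vartheta$. Given $\vartheta$, the variables $C$ and $\mathcal C$ determine each other. In (i), this is because a rotation through $\delta^{b-a}$ changes the box by a bounded factor. In the other cases it follows from \eqref{rotate} and its derivatives, using $a+e=c\ge1$ in (ii), and $a\le b\le a+e$, $c=b+e$ in (iii) and (iv).

Let $(U,V)$ be $(x,u)$ in (i), $(v',v)$ in (ii) and (iii), and $(v'',v')$ in (iv). These are evaluated at $\theta_e$, centred at values depending only on $C$, and rescaled to unit size. Let $\delta^eM$ be $\tan\psi$ in (i), $-\frac12\sin2\psi$ in (ii) and (iii), and $-\frac12\tan2\psi$ in (iv). By \eqref{rotate}, given $(C,\vartheta)$, the variables $U_r$ and $S_r$ determine each other, and so do $N_r$ and $R_r$. In (ii) this uses $v'=2(x^2-u^2)$ and $|x|\gtrsim1$. In (ii) and (iii), the term of \eqref{rotate} containing $v''$ is known up to an error $\delta^{a+2e}\le\delta^{c+w}$, and so has no effect.

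The variables $C$ and $Q_w$ depend only on $(p,\theta_e)$, and $p$ is independent of $\theta$. Therefore
\[ h(M_r\mid C,Q_w)=G(e+r)-G(e),\qquad h(Q_r\mid C)=h(Q_r\mid C,\vartheta). \]
Moreover $h(U_r\mid C,T_w)\ge h(S_r\mid\mathcal C,R_w,\vartheta)$. Lemma~\ref{local} applies, and (a) follows from
\[ I_r\le h(Q_r\mid C,\vartheta)-h(Q_r\mid C,\vartheta,N_r)\le h(N_r\mid C,\vartheta). \]

For (b), take $C=(\vartheta,B(a,b,c))$ and
\[ U=\delta^{-b}(u-u_b),\quad V=\delta^{-c}\big(v+4x_au-(v+4x_au)_c\big),\quad M=-4\delta^{-a}(x-x_a). \]
Given $C$, the variable $Q_r$ is equivalent to $B(a,b+r,c+r)$, and $T_r$ is equivalent to $B(a+r,b,c+r)$. Thus $I_w=I(a,b)$, and Lemma~\ref{local} applies.
\end{proof}

The following lemma adds up horizontal and vertical information along a path. Its proof constructs a function of two scales that accounts for both kinds at once.

\begin{lemma}\label{path}
Let $X:[0,1]\to\mathbb R$ be nondecreasing, with increments at most those of $H(\cdot,1,1)$. Let $0\le\lambda<1$, and let $f=X'$ on $(\lambda,1)$ and $f=0$ elsewhere. If $\lambda\ge1/2$, then
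\[ H(\lambda,1,1)-H(\lambda,\lambda,1)\ge\int_\lambda^1f\boxplus g. \]
If $\lambda<1/2$, then for every path $\Gamma$ from $(\lambda,2\lambda)$ to $(1,1)$,
\[ H(\lambda,1,1)-H(\lambda,\lambda,2\lambda)\ge\int_\Gamma Y\,db+Z\,dc. \]
\end{lemma}
\begin{proof}
Fix $a$ and $e$ with $f(a),g(e)>0$ and $a+e<1$. Suppose that $\tilde a\le a$, $\tilde b=a+e+O(w)$ and $\tilde c\le\min\{1,\tilde a+\tilde b\}$. Then
\begin{equation}\label{horizontal}
H(\tilde a,\tilde b+r,\tilde c)-H(\tilde a,\tilde b,\tilde c)\ge(f(a)\oplus g(e))r-o(w).
\end{equation}
For $\tilde a=a$ this is Lemma~\ref{transfer}(a) in situation (i). Its hypotheses hold by submodularity and by differentiability of $X$ at $a$ and of $G$ at $e$. The case $\tilde a<a$ follows by submodularity. Taking $\tilde a=\lambda$ and $\tilde c=1$ proves the first assertion.

Let $\lambda<1/2$. For nonnegative integers with $l\le i+j$, write
\[ H[i,j,l]=H(\lambda+iw,\lambda+jw,2\lambda+lw),\qquad I[i,j]=I(\lambda+iw,\lambda+jw). \]
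Define
\[ F(j,l)=H[(l-j)_+,j,l]-\sum_{0\le i<l-j}\big(H[i+1,l-i,l]-H[i,l-i,l]\big). \]
Direct cancellation gives
\begin{equation}\label{Fh}
F(j+1,l)-F(j,l)=H[(l-j)_+,j+1,l]-H[(l-j)_+,j,l].
\end{equation}
By submodularity this is nonincreasing in $l$. Equivalently, $F(j,l+1)-F(j,l)$ is nonincreasing in $j$. The latter difference is nonnegative for $j>l$. For $j\le l$ it is at least $I[l-j,j]$, because each existing term of the sum decreases when $l$ increases by one, and the new term is $H[l-j+1,j+1,l+1]-H[l-j,j+1,l+1]$. Consequently
\begin{equation}\label{Fv}
F(j,l+1)-F(j,l)\ge I[i,l-i]\qquad\text{whenever }0\le i\le l-j.
\end{equation}

Choose a monotone lattice path from $(0,0)$ whose image under the map $(j,l)\mapsto(\lambda+jw,2\lambda+lw)$ stays in $[0,1]^2$, remains within $O(w)$ of $\Gamma$, and ends within $w$ of $(1,1)$ in each coordinate. The increments of $F$ along it are nonnegative. Their sum is $H(\lambda,1,1)-H(\lambda,\lambda,2\lambda)+O(w)$.

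For all but finitely many $b$ there is just one point $(b,c)\in\Gamma$. By \eqref{horizontal} and \eqref{Fh}, the increment of $F$ on the horizontal step over $b$ is at least $Y(b,c)w-o(w)$.

Similarly, for all but finitely many $c$ there is just one point $(b,c)\in\Gamma$. Let $(j,l)\to(j,l+1)$ be the vertical step at height $c$. Suppose that $c=a_1+a_2+e$, where $a_1<\min\{a_2,c-b\}$ and $f(a_1),f(a_2),g(e)>0$. Choose $i$ with $\lambda+iw=a_1+O(w)$. For small $w$, both $i\le l-j$ and $\lambda+(i+1)w\le a_2$ hold. The hypotheses of Lemma~\ref{transfer}(b) then hold for $I[i,l-i]$, with $\alpha=f(a_1)$ by the assumption on $X$, and with $\beta=f(a_2)\oplus g(e)$ by \eqref{horizontal}. So by \eqref{Fv}, the increment on this step is at least $Z(b,c)w-o(w)$. Fatou's lemma completes the proof.
\end{proof}

It remains to find a good path. This is done first for \emph{step functions}, meaning maxima of finitely many functions $\alpha\mathbf 1_J$ with $0<\alpha\le1$ and $J\subseteq[0,\infty)$ a nondegenerate compact interval. For these, put
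\[ (f\star g)(b)=\max_af(a)\oplus g(b-a), \]
which is again a step function. In the next two lemmas $f$ and $g$ are arbitrary functions, and $\tau\in(0,1]$.

\begin{lemma}\label{steps}
Let $f$ and $g$ be step functions. Suppose that the intervals defining $f$ are disjoint, that $f(0)>0$, and that $g$ is $\tau$-dense on $[0,n]$. Then there is a path $\Gamma$ from $(0,0)$ to $(n,n)$ with the following properties.

\emph{(a)} $\displaystyle\int_\Gamma\max_{a\ge c-b}\big(f(a)\oplus g(b-a)\big)\,db\ge\mm_\tau(f;0,n)$. In particular $\displaystyle\int_0^nf\star g\ge\mm_\tau(f;0,n)$.

\emph{(b)} For all but finitely many $c$, if $(b,c)\in\Gamma$ and $(f\star f\star g)(c)>0$, then this value equals $f(a_1)\oplus f(a_2)\oplus g(c-a_1-a_2)$ for some $a_1\le\min\{a_2,c-b\}$.
\end{lemma}
\begin{proof}
Write $y_a=(f\mathbf 1_{[a,\infty)})\star g$, and let $\pi(b)$ be the last point of $\supp f$ in $[0,b]$. The interval $[0,n)$ will be divided into blocks $[a,a')$, and a function $\rho$ will be defined on each block. Every block starts at a point $a$ with $f>0$ on a right neighbourhood of $a$, and the first starts at 0. The aim is the inequality
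\begin{equation}\label{block}
\int_a^{a'}y_{\rho(b)}(b)\,db\ge\int_a^{a'}f+\tau(a'-a).
\end{equation}

Suppose first that $f(a)+g(0)<1$. Let $a^*$ be the right endpoint of the interval of $f$ containing $a$, and let $a'$ be the left endpoint of the next one, both truncated at $n$. Put $\rho=\pi$. The integrand in \eqref{block} is at least $f(b)+g(0)\ge f(b)+\tau$ on $[a,a^*]$. On $(a^*,a')$ it is at least $g(b-a^*)$. This proves \eqref{block}.

Now suppose that $f(a)+g(0)\ge1$, so that $y_a=1$ on a right neighbourhood of $a$. If $y_a=1$ on all of $[a,n]$, take $[a,n)$ as the last block, with $\rho=a$. It contributes $n-a$. Otherwise put
\[ m=\inf\{b>a:y_a(b)<1\},\quad a^*=\pi(m),\quad a'=\min\{n,\inf(\supp f\cap(m,\infty))\}. \]
Let $m'=\sup\{b\in(m,a'):y_a(b)<1\}$, or $m'=m$ if $a'=m$. Put $\rho=a$ on $[a,a^*]\cup(m',a')$, where $y_a=1$. Put $\rho=\pi=a^*$ on $(a^*,m']$. The left side of \eqref{block} is then at least
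\begin{equation}\label{three}
(a^*-a)+\int_0^{m'-a^*}g+(a'-m').
\end{equation}
If $y_a(b)<1$, then $f(r)+g(b-r)\le1$ for all $r\ge a$. Integrating over $r\in[a,a^*]$, and letting $b\to m'$ through such points, gives
\[ a^*-a\ge\int_a^{a^*}f+\int_{m'-a^*}^{m'-a}g. \]
Since $f=0$ on $(a^*,a')$, this and \eqref{three} give \eqref{block}.

The process terminates. Indeed, each block either ends at $n$, ends at the start of a later interval of $f$, or has $a'=m$. In the last case the next block is of the first kind. Summing over the blocks gives $\int_0^ny_{\rho(b)}(b)\,db\ge\mm_\tau(f;0,n)$.

Let $\Gamma$ be the graph of the nondecreasing piecewise linear function
\[ b\mapsto\min\Big\{n,\ \inf_{b\le\beta<n}(\beta+\rho(\beta))\Big\}, \]
completed by vertical segments. On the graph $c-b\le\rho(b)$, which proves (a).

For (b), call a pair $a_1\le a_2$ \emph{optimal} for $c$ if it attains the positive value $(f\star f\star g)(c)$. Optimal pairs exist by symmetry, and they form a compact set. It suffices to prove that
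\begin{equation}\label{nocross}
\beta+\rho(\beta)<c<n\quad\Longrightarrow\quad\text{some optimal pair has }a_1\le c-\beta.
\end{equation}
To see that this suffices, let $(b,c)\in\Gamma$, where $b>0$ and $c$ is not the height of a horizontal segment. For each $b'<b$ there is $\beta\ge b'$ with $\beta+\rho(\beta)<c$. Then (b) follows from \eqref{nocross} by letting $b'\to b$. The case $b=0$ is trivial.

If $c>\beta+\pi(\beta)$, every optimal pair works. Either $a_1\le\pi(\beta)<c-\beta$, or else $a_1>\beta$ and $c-\beta>c-a_1\ge a_2\ge a_1$. This proves \eqref{nocross} wherever $\rho=\pi$.

At every other point $\beta$, the value $\rho(\beta)$ is the start $a$ of the block, and $y_a=1$ on $[\beta,q]$. Here $q$ is $a^*$, $a'$ or $n$, according to where $\beta$ lies. There are three cases.

If $c\le a+q$, then $y_a(c-a)=1$. So there is a pair of value 1 with $a_1=a<c-\beta$. This covers the case $q=n$, so it may now be assumed that $q\in\supp f$.

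If $a+q<c\le a^*+q$, then $y_a(c-q)=1$. So there is a pair of value 1 with $a_2=q$ and $a_1\le c-q\le\min\{q,c-\beta\}$.

If $c>a^*+q$, then $c>\beta+\pi(\beta)$, which has already been treated.
\end{proof}

\begin{lemma}\label{mann}
Let $0\le\lambda<n\le2$, and let $f,g:\mathbb R\to[0,1]$ be measurable. Suppose that $g$ vanishes on $(-\infty,0]$ and is $\tau$-dense on $[0,n]$, and that $\lambda$ is the least point of the essential support of $f$. Then
\[ \int_\lambda^nf\boxplus g\ge\mm_\tau(f;\lambda,n). \]
Suppose also that $\lambda<1/2$, that $n\ge1$, and that $f$ is $\xi$-dense on $[\lambda,1]$ for some $\xi>0$. Then
\[ \sup_\Gamma\int_\Gamma(Y\,db+Z\,dc)+\int_1^nf\boxplus g\ge\mm_\tau(f;\lambda,n)+\min\{1,2\xi+\tau\}(1-2\lambda), \]
where the supremum is over paths from $(\lambda,2\lambda)$ to $(1,1)$.
\end{lemma}
\begin{proof}
Set $f$ and $g$ to zero beyond $n$, fix a small $\epsilon>0$, and divide $\mathbb R$ into intervals of length $\ell$. Call an interval good if $f$ is within $\epsilon$ of a constant on all but an $\epsilon$-proportion of it. For small $\ell$ the other intervals have total length less than $\epsilon$. On the concentric closed subinterval of length $(1-10\epsilon)\ell$ of each good interval, let $\tilde f$ be that constant minus $\epsilon$, if this is positive. Let $\tilde f=0$ elsewhere. Define $\tilde g$ in the same way, with the same $\ell$.

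Then $\|f-\tilde f\|_1+\|g-\tilde g\|_1\lesssim\epsilon$. Put $\ell_0=5\epsilon\ell$. If $\tilde f(a)>0$, then $f\ge\tilde f(a)$ on at least $4/5$ of each of $(a-\ell_0,a)$ and $(a,a+\ell_0)$, and the same holds for $g$. It follows that
\begin{equation}\label{minorant}
\begin{aligned}
Y(b,c)&\ge\tilde f(a)\oplus\tilde g(b-a)&&\text{if }a\ge c-b,\\
Z(b,c)&\ge\tilde f(a_1)\oplus\tilde f(a_2)\oplus\tilde g(c-a_1-a_2)&&\text{if }a_1\le\min\{a_2,c-b\}.
\end{aligned}
\end{equation}
For the first inequality, replace $a$ by $a+r$ with $r\in(0,\ell_0)$. At least $3/5$ of these $r$ are suitable. For the second, replace $(a_1,a_2)$ by $(a_1-r_1,a_2+r_2)$ with $r_1,r_2\in(0,\ell_0)$. At least $4/5$ of the $r_1$ are suitable, and for each of them at least $2/5$ of the $r_2$ are. Likewise $\tilde f\star\tilde g\le f\boxplus g$.

Put $\tau'=\tau-\sqrt\epsilon$, and let $e_0$ minimise $\int_0^r\tilde g-\tau'r$ over $r\in[0,n]$. Then $e_0\lesssim\sqrt\epsilon$, and $\tilde g$ is $\tau'$-dense on $[e_0,n]$. For the first assertion let $\lambda'=\min\supp\tilde f$. For the second, choose $\lambda'$ by the same minimisation, so that $\tilde f$ is $(\xi-\sqrt\epsilon)$-dense on $[\lambda',1]$. In both cases $\lambda'\to\lambda$ as $\epsilon\to0$.

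Apply Lemma~\ref{steps} on $[0,n-\lambda'-e_0]$ to the restrictions $f_0$ and $g_0$ of $\tilde f(\lambda'+\cdot)$ and $\tilde g(e_0+\cdot)$ to $[0,\infty)$. Letting $\epsilon\to0$ proves the first assertion.

In the second case, Lemma~\ref{steps}(a) on each initial subinterval shows that $f_0\star g_0$ is $\min\{1,\xi+\tau-2\sqrt\epsilon\}$-dense on $[0,1-2\lambda'-e_0]$. A further application, with $f_0\star g_0$ in place of $g$, shows that $f_0\star f_0\star g_0$ is $\min\{1,2\xi+\tau-3\sqrt\epsilon\}$-dense there. Take the path for $(f_0,g_0)$, translate it by $(\lambda'+e_0,2\lambda'+e_0)$, truncate both coordinates at 1, and join it to $(\lambda,2\lambda)$. Lowering $c$ can only increase $Y$. The second assertion now follows from Lemma~\ref{steps} and \eqref{minorant} as $\epsilon\to0$.
\end{proof}

Return to $g=G'$. In the next two lemmas, $\xi$ is any number satisfying
\begin{equation}\label{xi}
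0<\xi\le1-\tau,\qquad \xi\ge\frac{d-2\tau}{4},\qquad \xi\ge\frac{d-1-\tau}{2}.
\end{equation}

\begin{lemma}\label{euclid}
Let $X$ be as in Lemma~\ref{path}, with $X(0)=0$. Let $\lambda$ minimise $X(a)-\xi a$ on $[0,1]$, suppose that $\lambda<1$, and let $f=X'\mathbf 1_{(\lambda,1)}$. Then for $1\le n\le2$,
\begin{equation}\label{key}
H(\lambda,1,1)-X(\lambda)+\int_1^nf\boxplus g\ge d-\xi-(\xi+\tau)(1-\lambda)+\mm_\tau(f;\lambda,n).
\end{equation}
Moreover, $H(0,1,1)\ge d-\xi$.
\end{lemma}
\begin{proof}
By the choice of $\lambda$, the function $f$ is $\xi$-dense on $[\lambda,1]$, and $X(\lambda)\le\xi\lambda$. Put $\zeta=\min\{1,2\xi+\tau\}$. By Lemmas~\ref{path} and~\ref{mann}, the inequality \eqref{key} follows from
\begin{equation}\label{base}
H(\lambda,\lambda,\min\{2\lambda,1\})-\xi\lambda+(\xi+\tau)(1-\lambda)+\zeta(1-2\lambda)_+\ge d-\xi.
\end{equation}
To check this, use \eqref{frost}. For $\lambda\le1/2$ the first term is at least $s\lambda$. The resulting affine function of $\lambda$ equals $\xi+\tau+\zeta$ at $0$ and $(s+\tau)/2$ at $1/2$, and both are at least $d-\xi$ by \eqref{xi}. For $\lambda\ge1/2$ and $s\le2$, the first term is at least $d$, which suffices. For $\lambda\ge1/2$ and $s>2$, it is at least $s\lambda-2\lambda+1$. The resulting affine function equals $(s+\tau)/2$ at $1/2$ and $d-\xi$ at $1$. This proves \eqref{base}.

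For the last assertion take $X(a)=H(a,1,1)-H(0,1,1)$. If the minimum is at $\lambda=1$, then $H(0,1,1)\ge H(1,1,1)-\xi\ge d-\xi$. Otherwise use \eqref{key} with $n=1$, together with $\mm_\tau(f;\lambda,1)\ge(\xi+\tau)(1-\lambda)$.
\end{proof}

A Korányi $\delta$-ball in $\mathbb V_\theta^\perp$ is essentially a $\delta\times\delta^2$ rectangle in the coordinates $(u,v)$. The next lemma shows that one further unit of information is gained by refining $v$ from scale $\delta$ to scale $\delta^2$. The proof balances two lower bounds, in which the information lost along the fibres appears with opposite signs.

\begin{lemma}\label{koranyi}
Suppose that $d+2\tau\ge3$ and that $|x|\gtrsim1$ on $\supp\PP$. Then
\[ h(u_1,v_2\mid\vartheta)\ge1+d-\xi. \]
\end{lemma}
\begin{proof}
Define
\[ \Lambda(a,c)=h(x_a,u_1,v_c\mid\vartheta),\quad W(c)=\Lambda(0,c),\quad K(a,b,c)=h(v''_a,v'_b,v_c\mid\vartheta). \]
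These functions are nondecreasing and 1-Lipschitz in each argument, and $\Lambda$ and $K$ are submodular. The pair $(v',v'')$ gives linear coordinates for $z^2$, and $|z|\gtrsim1$. Hence, for $a\le1\le c$,
\[ \Lambda(a,1)=H(a,1,1),\qquad K(1,1,c)=\Lambda(1,c),\qquad K(c,c,c)=H(c,c,c)\ge dc. \]
If $a,b,c\ge1$ and $\lambda\le1$, the increments of $K(a,b,\cdot)$ are at most those of $\Lambda(\lambda,\cdot)$.

\emph{Step 1.} The following holds for a.e.~$c\in(1,2)$ and a.e.~$a\in(1,c)$. Put $e=(c-a)/2$ and $b=a+e$, and let $\alpha=\partial_aK(a,b^+,c^+)$, where $b^+>b$ and $c^+>c$. Then for each $\lambda\in[0,1]$, along $w=2^{-j}$,
\begin{equation}\label{corner}
\Lambda(\lambda,c+w)-\Lambda(\lambda,c)\ge(\alpha\oplus g(e))w-o(w).
\end{equation}

Situation (iv) of Lemma~\ref{transfer} gives
\[ K(a,b+r,c)-K(a,b,c)\ge(\alpha\oplus g(e))r-o(w). \]
If $(a,c)$ is replaced by $(a+w,c+w)$, the left side decreases by at most
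\[ D_w=\big[K(a,b+w,c)-K(a,b,c)\big]-\big[K(a+w,b+w,c+w)-K(a+w,b,c+w)\big]. \]
If $D_w=o(w)$, then situation (iii) at $(a+w,b,c)$ gives \eqref{corner}. To estimate $D_w$, put
\begin{align*}
\phi_a(e)&=K(a+w,a+e,a+2e)-K(a,a+e,a+2e),\\
\psi_c(e)&=K(c-2e+w,c-e,c+w)-K(c-2e+w,c-e,c).
\end{align*}
Both take values in $[0,w]$. By submodularity $\phi_a$ is nonincreasing and $\psi_c$ is nondecreasing. Changing first $a$ and then $c$, and using submodularity again, gives
\[ 0\le D_w\le[\phi_a(e)-\phi_a(e+w)]+[\psi_c(e)-\psi_c(e-w)]. \]
Integrate the first bracket in $e$ with $a$ fixed, and the second with $c$ fixed. This gives $\iint D_w\,da\,dc\lesssim w^2$. So $\sum_j2^jD_{2^{-j}}<\infty$ almost everywhere, which completes Step 1.

\emph{Step 2.} Let $n$ be the least number in $[1,2]$ with $W(2)-W(n)=2-n$. It suffices to show that
\begin{equation}\label{goal}
W(n)\ge d-\xi+n-1.
\end{equation}
For $n=1$ this is Lemma~\ref{euclid}, so let $n>1$ and fix $\epsilon\in(0,n-1)$. The points where $W'$ exists and is less than 1 have positive measure in $(n-\epsilon,n)$. Choose two such points $n_1<n_2$, with Step 1 valid for $c=n_1$. Put
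\[ X(a)=\Lambda(a,n)-W(n),\qquad L=X(1),\qquad E=G(n_2-1)-\tau(n_2-1)\ge0. \]
The function $X$ on $[0,1]$ satisfies the hypothesis of Lemma~\ref{path}.

Situation (ii) of Lemma~\ref{transfer} has two consequences. First, for each $\lambda\in[0,1)$,
\begin{equation}\label{fromx}
\partial_c\Lambda(\lambda,c)\ge\big((X'\mathbf 1_{(\lambda,1)})\boxplus g\big)(c)\quad\text{for a.e.~}c\in(1,n).
\end{equation}
Second, $X'(a)\oplus g(n_2-a)\le W'(n_2)<1$, so that $X'(a)+g(n_2-a)\le1$. Integrating this gives
\begin{equation}\label{xreflect}
X(1)-X(m)\le(1-\tau)(1-m)+E\qquad(0\le m\le1).
\end{equation}

Choose a nondecreasing piecewise constant function $\beta$ on $[1,n_1]$ whose graph, including its jumps, lies in the strip $a+n_1<2b<a+n_2$. Put
\[ f_1(a)=\partial_aK(a,\beta(a),n)\,\mathbf 1_{(1,n_1)}(a),\qquad L_1=\int f_1,\qquad g_1(e)=g(e/2). \]
The function $g_1$ is $\tau$-dense on $[0,2]$. By Step 1, for each $\lambda\in[0,1]$,
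\begin{equation}\label{froma}
\partial_c\Lambda(\lambda,c)\ge(f_1\boxplus g_1)(c)\quad\text{for a.e.~}c\in(1,n_1).
\end{equation}
Step 1 at $c=n_1$ also gives $f_1(a)+g_1(n_1-a)\le1$ for a.e.~$a$. Hence
\begin{equation}\label{areflect}
\int_m^{n_1}f_1\le(1-\tau)(n_1-m)\qquad(1\le m\le n_1).
\end{equation}

\emph{Step 3.} Follow the increments of $K(a,b,n)$ from $(a,b)=(1,1)$ to $(1,\beta(1))$, then along the graph of $\beta$, and then to $(n,n)$. The segments in the $a$-direction on the graph contribute $L_1$, and the final part contributes at most $2\epsilon$. On the remaining segments $a\le b$ and $2b-n_2<a$. There, situation (iii) with $c=n_2$ gives $\partial_bK(a,b,n)+g(n_2-b)\le1$. So these segments contribute at most
\[ n_2-1-G(n_2-1)\le(1-\tau)(n-1)-E. \]
Since $K(1,1,n)=W(n)+L$ and $K(n,n,n)\ge dn$, it follows that
\begin{equation}\label{first}
W(n)\ge dn-L-L_1-(1-\tau)(n-1)+E-2\epsilon.
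\end{equation}
If $L\le\xi$, then \eqref{areflect}, \eqref{first} and $d+2\tau\ge3$ give \eqref{goal} up to an error $2\epsilon$.

Suppose that $L>\xi$. Then the minimiser $\lambda$ in Lemma~\ref{euclid} is less than 1. Let $f$ be as in that lemma. Let $a_0$ be the least point of the essential support of $f_1$, or $a_0=n_1$ if $f_1=0$ a.e. By \eqref{xreflect} and $X(\lambda)\le\xi\lambda$,
\[ \mm_\tau(f;\lambda,a_0)\ge L-\xi\lambda+\tau(a_0-\lambda)-E. \]
So \eqref{key}, with $a_0$ in place of $n$, and \eqref{fromx} give
\[ \Lambda(\lambda,a_0)-X(\lambda)\ge d-2\xi+L+\tau(a_0-1)-E. \]
Next, \eqref{froma}, \eqref{areflect} and Lemma~\ref{mann} give
\[ \Lambda(\lambda,n_1)-\Lambda(\lambda,a_0)\ge\mm_\tau(f_1;a_0,n_1)\ge L_1+\tau(n_1-a_0). \]
Since $W(n)=\Lambda(\lambda,n)-X(\lambda)$, these combine to give
\begin{equation}\label{second}
W(n)\ge d-2\xi+L+L_1+\tau(n-1)-E-\epsilon.
\end{equation}
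Adding \eqref{first} and \eqref{second} yields
\[ 2W(n)\ge2(d-\xi)+(d+2\tau-1)(n-1)-3\epsilon\ge2(d-\xi+n-1)-3\epsilon. \]
In both cases, letting $\epsilon\to0$ proves \eqref{goal}.
\end{proof}

The last lemma provides the examples.

\begin{lemma}\label{example}
For each $s\in(0,4)$ there is a compact set $A\subseteq\HH$ with $\dim A=s$ and the following property. For each $\tau\in(0,1)$, there is a set of angles of dimension at least $\tau$ on which
\[ \dim_E\Pt A\le\begin{cases}(3d+2\tau)/4&\text{if }d<2,\\(d+1+\tau)/2&\text{if }d\ge2.\end{cases} \]
\end{lemma}
\begin{proof}
Take $\delta_1$ small and $\delta_{k+1}\le\exp(-1/\delta_k)$. Suppose first that $d<2$, and put $N_k=\lceil\delta_k^{-d/4}\rceil$. The lattice $N_k^{-1}\mathbb Z^2\times N_k^{-2}\mathbb Z$ is a subgroup of $\HH$, and it is $N_k^{-1}$-separated in the Korányi metric. Starting from $[0,1]^3$, let generation $k$ consist of the Euclidean cubes of side $\delta_k$ that are centred at lattice points and lie in a cube of generation $k-1$. Let $A$ be the limit set. Let $\mu$ divide the mass of each cube equally among its children. A cube of generation $k-1$ has about $\delta_{k-1}^3N_k^4$ children, and each of them has mass $\delta_k^{d+o(1)}$.

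Let $B$ be a Korányi ball of radius $r\in[\delta_k,\delta_{k-1})$. The cubes of generation $k$ have Korányi diameter $\lesssim\delta_k^{1/2}\lesssim N_k^{-1}$. If $r\ge N_k^{-1}$, then $B$ meets $\lesssim(N_kr)^4$ of them, so
\[ \mu(B)\le\delta_{k-1}^{d-3-o(1)}r^4\le r^{d+1-o(1)}. \]
If $r<N_k^{-1}$, then $B$ meets $O(1)$ of them. The double of $B$ meets each vertical line in a segment of length $\lesssim r^2$. Counting cubes of generation $k+1$ therefore gives
\[ \mu(B)\le\delta_k^{d-o(1)}\min\{1,r^2/\delta_k\}\le r^{\min\{2d,d+1\}-o(1)}. \]
Hence $\dim A\ge\min\{2d,d+1\}=s$.

If $d\ge2$, put $N_k=\lceil\delta_k^{-(d-1)/2}\rceil$ and carry out the construction in the plane, with the lattices $N_k^{-1}\mathbb Z^2$. The resulting measure gives a disc of radius $r$ mass at most $r^{d-1-o(1)}$. Let $A$ be the product of the limit set with $[0,1]$. The product measure shows that $\dim A\ge d+1=s$. In both cases $\dim_EA\le d$, so $\dim A=s$ by \eqref{compare}.

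Suppose that $\tan\theta=j/q$, with $0\le j\le q$ coprime. At the lattice points in the unit cube, $u$ takes $\lesssim N_kq$ values, all in $N_k^{-1}(j^2+q^2)^{-1/2}\mathbb Z$. For two lattice points with the same $u$, the values of $x$ differ by an element of $N_k^{-1}(j^2+q^2)^{1/2}\mathbb Z$. So when $d<2$, their values of $v$ differ by an element of $N_k^{-2}\mathbb Z$. Consequently, for every angle within $O(\delta_k)$ of $\theta$, the projection of $A$ is covered by $\lesssim N_k^3q$ discs of radius $\delta_k$ if $d<2$, and by $\lesssim N_kq/\delta_k$ such discs if $d\ge2$.

By the proof of Jarník's theorem \cite[Theorem 10.3]{falconer}, there is a set of angles of dimension at least $\tau$ that have such an approximation, with $q\lesssim\delta_k^{-\tau/2}$, for all large $k$. These angles satisfy the stated bound.
\end{proof}

The two theorems now follow from Lemmas~\ref{euclid}, \ref{koranyi} and~\ref{example}.

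\begin{proof}[Proof of Theorems~\ref{main} and~\ref{main2}]
Put
\[ \kappa(s,\tau)=\min\left\{d,\ \frac{3d+2\tau}{4},\ \frac{d+1+\tau}{2},\ 2\right\}. \]
Let $\mu$ and $\nu$ be as at the start of this section. If $d>3-\tau$, decrease $s$ until $d=3-\tau$. This does not change $\kappa$, and it preserves the inequality $d+2\tau\ge3$. The supremum of $d-\xi$ over the numbers satisfying \eqref{xi} is then $\kappa$. Lemma~\ref{euclid} holds for every ultrafilter, so
\[ \liminf_{k\to\infty}\ -k^{-1}\log_2\PP(u_1,v_1\mid\vartheta)\ge\kappa\quad\text{for a.e.~}\omega. \]
By Fubini's theorem, for $\nu$-a.e.~$\theta$ this holds for $\mu$-a.e.~$p$. Fix such a $\theta$, and let $\epsilon>0$. The conditional probability above is the $\mu$-measure of the level set of $(u_1,v_1)$ containing $p$. On a set of $p$ of positive measure, it is at most $\delta^{\kappa-\epsilon}$ for all $k\ge k_0$. The preimage under $\Pt$ of a Euclidean $\delta$-disc meets $O(1)$ of these level sets. The mass distribution principle therefore gives
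\begin{equation}\label{conclusion1}
\dim_E\Pt(\supp\mu)\ge\kappa(s,\tau)\quad\text{for $\nu$-a.e.~}\theta.
\end{equation}
Under the hypotheses of Lemma~\ref{koranyi}, the same argument with $(u_1,v_2)$ gives
\begin{equation}\label{conclusion2}
\dim\Pt(\supp\mu)\ge1+\kappa(s,\tau)\quad\text{for $\nu$-a.e.~}\theta.
\end{equation}

Suppose that the bound in Theorem~\ref{main} fails. Then for some $\sigma'<\sigma$, the set $\{\theta:\dim_E\Pt A<\sigma'\}$ has dimension greater than some $\tau<1$ that exceeds the stated bound. For this $\tau$ it follows that $\kappa(s,\tau)\ge\sigma$. Choose $s'<s$ with $\kappa(s',\tau)>\sigma'$, and an $s'$-Frostman probability measure $\mu$ with compact support in $A$. The set
\[ \{\theta:\dim_E\Pt(\supp\mu)<\sigma'\} \]
is Borel, since the Hausdorff content of $\Pt(\supp\mu)$ is upper semicontinuous in $\theta$. It has dimension greater than $\tau$, so it supports a $\tau$-Frostman measure $\nu$. This contradicts \eqref{conclusion1}.

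The bound in Theorem~\ref{main2} is proved in the same way. If $\tau$ exceeds it, then $d+2\tau>3$ and $1+\kappa(s,\tau)\ge\sigma$. Take $s'>2$ sufficiently close to $s$. Then $\mu$ gives no mass to the vertical axis, and $\nu$ has no atoms, so $x\ne0$ at some point of $\supp\mu\times\supp\nu$. After both measures are restricted to small neighbourhoods, $|x|\gtrsim1$, and \eqref{conclusion2} gives the contradiction.

For sharpness, let $A$ be the set from Lemma~\ref{example}. If $\tau>0$ is less than the bound in Theorem~\ref{main}, then $\dim_E\Pt A<\sigma$ on a set of angles of dimension at least $\tau$. So equality holds in Theorem~\ref{main}. By \eqref{compare}, $\dim_E\Pt A<\sigma-1$ implies $\dim\Pt A<\sigma$. Replacing $\sigma$ by $\sigma-1$ in Theorem~\ref{main}, with $d=s-1$, gives exactly the second and third terms in Theorem~\ref{main2}. This proves its last assertion.
\end{proof}

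\end{document}
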